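# A sharp Freiman–Bilu theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a finite subset of a torsion-free abelian group with $|A+A|\le K|A|$, where $K\ge 3$. We show that $A$ is covered by $K^{O(\log\log K)}$ translates of a generalized arithmetic progression of rank at most $\log_2K+1$ and size at most $|A|$. This answers a 2006 question of Green and Tao. By an example of Lovett and Regev, the bound is optimal up to the implied constant. We also prove a version for arbitrary abelian groups, and a version with polynomially many translates. The main tool is the dimension-compression argument for sup-convolutions.

## 1. Introduction

Throughout, $A$ is a finite nonempty subset of an abelian group $G$, and
$$|A+A|\le K|A|,\qquad L=2+\log K .$$
Logarithms without a subscript are natural, and implied constants are absolute.

A *coset progression* of rank $d$ is a set
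$$P=H+\{a_1y_1+\dots+a_dy_d:\ a_i\in\mathbb Z,\ 0\le a_i<N_i\},$$
where $H$ is a finite subgroup. Its *size* is $|H|\prod N_i$, and it is *proper* if its size equals $|P|$. When $H=\{0\}$ we call it a *progression*. A *convex progression* of rank $d$ is a set $\phi(Q\cap\mathbb Z^d)$, where $Q\subset\mathbb R^d$ is a symmetric convex body and $\phi:\mathbb Z^d\to G$ is a homomorphism. Its size is $|Q\cap\mathbb Z^d|$.

### Previous results

Freiman and Bilu [B] showed that, for torsion-free $G$, the set $A$ has large intersection with a progression of rank at most $\log_2K+\varepsilon$ and size at most $|A|$. Green and Tao [GT, Theorem 1.7] showed that $A$ is covered by
$$\exp(O(K^3\log^3K))\,\varepsilon^{-O(K)}$$
translates of such a progression. In the remarks after that theorem they asked whether this can be improved significantly when $\varepsilon=1$. They suggested that a bound such as $K^{C(\log\log K)^C}$ might be possible, "though probably quite difficult".

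The strongest later bounds allow a larger rank.

* Raghavan [R], improving on Sanders and Konyagin [S] and incorporating an observation of Yip, covers $A$ by $e^{O(L\log L)}$ translates of a set of size $e^{O(L\log L)}|A|$. That set is the sum of a subgroup and a convex progression of rank $O(L\log L)$.
* Gowers, Green, Manners and Tao [GGMT, Theorem 1.3] proved the weak polynomial Freiman–Ruzsa theorem: if $A\subset\mathbb Z^n$, then some $A'\subset A$ with $|A'|\ge K^{-O(1)}|A|$ has affine dimension $O(\log K)$. This gives no bound on the size of a progression.

### New results

**Theorem 1.** *Let $0<\varepsilon\le1$. Then $A$ is covered by $(L/\varepsilon)^{O(L)}$ translates of a proper coset progression $P$ with*
$$\operatorname{rank}P\le\lfloor\log_2K+\varepsilon\rfloor,\qquad |P|\le(L/\varepsilon)^{O(L)}|A|.$$
*If $G$ is torsion-free, we may take $P$ to be a proper progression with $|P|\le|A|$.*

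This answers the question of Green and Tao, with the first power of $\log\log K$. It also strengthens Raghavan's theorem: the rank falls from $O(L\log L)$ to $\log_2K+\varepsilon$, and the convex progression becomes an ordinary one.

Both the rank and the dependence on $K$ are sharp. The sets $\{1,\dots,N\}^k$ have doubling less than $2^k$, and covering them by progressions of rank less than $k$ takes at least $N$ translates. For the covering number, Lovett and Regev [LR] proved the following. For each $c\ge1$ there is $a>0$ such that, for large $n$, some finite $A\subset\mathbb R^n$ with $|A+A|\le5^n|A|$ has at most $n^{-an}|A|$ points in any translate of any progression of rank at most $cn$ and size at most $|A|$. Thus $K^{\Omega(\log\log K)}$ translates are necessary, even if rank $O(\log K)$ is allowed.

The same method gives polynomially many translates if the progression may be somewhat larger.

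**Theorem 2.** *Let $G$ be torsion-free and $0<\theta\le1$. Then $A$ is covered by $e^{O(L/\theta)}$ translates of a convex progression of rank $O(L/\theta)$ and size at most $e^{O(L^{1+\theta}/\theta)}|A|$.*

For fixed $\theta$, the rank and the number of translates have the order predicted by the polynomial Freiman–Ruzsa conjecture over $\mathbb Z$. We do not prove that conjecture, which also asks for size $e^{O(L)}|A|$.

### Method and attribution

Becker, Ivanisvili, Krachun and Madrid [BIKM, Theorem 2.1] prove sup-convolution inequalities by applying a known inequality on each fibre of a projection and then passing to the quotient; see also [MRSZ]. We apply this step to the addition map $G\times G\to G$. On the fibres we use the *best* sup-convolution inequality valid for functions supported on $A$. The unknown best constant cancels, and it follows that the extremizers have slowly growing convolution powers.

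This is an analogue of Raghavan's analysis of minimizers of an entropic functional, which builds on [GGMT]. The advantage of sup-convolution is that the constant $K$ is preserved exactly, while each dimension still contributes a factor $2$. For sums of independent random variables, each dimension contributes only $\sqrt2$. The passage from slow growth to a Bohr set in Section 4 follows ideas in [S] and [R].

### Standard tools

Write $\mathbf H$ for Shannon entropy and $*$ for ordinary convolution. For finitely supported probability measures we have $\mathbf H(\alpha*\beta)\ge\mathbf H(\alpha)$, and the Kaimanovich–Vershik inequality [KV] gives
$$\mathbf H(\alpha*\alpha)\le\mathbf H(\alpha*\alpha*\beta)\le2\mathbf H(\alpha*\beta)-\mathbf H(\beta).\tag{1}$$

We use Pinsker's inequality $\mathrm{KL}\ge2\,\mathrm{TV}^2$, where $\mathrm{TV}(\alpha,\beta)=\frac12\|\alpha-\beta\|_1$, and Minkowski's second theorem. We also use two lemmas of Ruzsa for finite nonempty sets (see [TV]):

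* the triangle inequality $|X||Y-Z|\le|X+Y||X+Z|$;
* the covering lemma, which says that $X$ is covered by at most $|X+Y|/|Y|$ translates of $Y-Y$.

## 2. Sup-convolutions

All functions in this section are nonnegative and finitely supported. Put
$$(f\star g)(z)=\max_{x+y=z}f(x)g(y).$$
Fixing $x$ at a maximum of $f$ gives the first inequality below. Multiplying it by its symmetric counterpart gives the second:
$$\|f\star g\|_1\ge\|f\|_\infty\|g\|_1,\qquad\|f\star g\|_1\ge\|f\|_2\|g\|_2.\tag{2}$$

The following is the compression step of [BIKM].

**Lemma 3.** *Let $\pi$ be a map between abelian groups such that $\pi(x+y)=\pi(x)+\pi(y)$ whenever $f(x)g(y)>0$. Let $f_s$ and $g_t$ be the restrictions of $f$ and $g$ to $\pi^{-1}(s)$ and $\pi^{-1}(t)$. If $\|f_s\star g_t\|_1\ge a(s)b(t)$ for all $s,t$, then $\|f\star g\|_1\ge\|a\star b\|_1$.*

*Proof.* If $s+t=r$, then $f_s\star g_t$ is supported on $\pi^{-1}(r)$ and is at most $f\star g$. Hence the sum of $f\star g$ over $\pi^{-1}(r)$ is at least $(a\star b)(r)$. Now sum over $r$. ∎

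The next lemma produces the exact rank. Its one-dimensional step is a level-set argument, as in [BIKM, Lemma 2.2].

**Lemma 4.** *Let $\varphi,\psi$ be functions on $\mathbb Z^d$ with $\|\varphi\|_2=\|\psi\|_2=1$. For one of $u=\varphi^2$ and $u=\psi^2$, there are maps $t_i:\mathbb Z^{d-i}\to\mathbb Z$, $1\le i\le d$, such that*
$$\sum_xu(x)2^{|S(x)|}\le\|\varphi\star\psi\|_1,\qquad S(x)=\{i:x_i\ne t_i(x_{i+1},\dots,x_d)\}.$$

*Proof.* For a function $v$ on $\mathbb Z$, put $\Delta v=2\sum v-\max v$. We claim that functions $f,g$ on $\mathbb Z$ satisfy
$$\|f\star g\|_1\ge(\Delta f^2)^{1/2}(\Delta g^2)^{1/2}.\tag{3}$$
By homogeneity, assume $\max f=\max g=1$. For $0<t<1$, the set $\{f\star g>t\}$ contains $\{f^2>t\}+\{g^2>t\}$. It therefore has at least $|\{f^2>t\}|+|\{g^2>t\}|-1$ elements. Integrating in $t$ gives
$$\|f\star g\|_1\ge\sum f^2+\sum g^2-1=\tfrac12(\Delta f^2+\Delta g^2),$$
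which proves (3).

Let $\Delta_i$ be $\Delta$ acting in the variable $x_i$. Applying (3) and Lemma 3 to the coordinates in turn, we get
$$\|\varphi\star\psi\|_1^2\ge(\Delta_d\cdots\Delta_1\varphi^2)(\Delta_d\cdots\Delta_1\psi^2).$$
Choose $u$ to give the smaller factor. Let $t_i(x_{i+1},\dots,x_d)$ be a value of $x_i$ maximizing $(\Delta_{i-1}\cdots\Delta_1u)(x_i,\dots,x_d)$. On this function, $\Delta_i$ acts as summation over $x_i$ with weight $1$ at $t_i$ and weight $2$ elsewhere. Hence $\Delta_d\cdots\Delta_1u=\sum_xu(x)2^{|S(x)|}$. ∎

We also need the discrete Brunn–Minkowski inequality
$$|X+Y+\{0,1\}^j|\ge2^j\sqrt{|X||Y|}$$
for finite $X,Y\subset\mathbb Z^j$. It is a case of [BIKM, Theorem 1.3], and goes back to [GT] and [MRSZ]. It implies that if $X$ is a finite subset of a real vector space and $U$ is the set of subset sums of $j$ independent vectors, then
$$|X+X+U|\ge2^j|X|.\tag{4}$$
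Indeed, split $X$ into pieces $X_i$ along cosets of the group generated by $U$, with $X_1$ largest. The sets $X_1+X_i+U$ are disjoint, and each has at least $2^j|X_i|$ elements.

## 3. Extremizers grow slowly

**Proposition 5.** *Let $0<\eta\le1$ and $p=2/(1+\eta)$. There are probability measures $\mu,\nu$ on $A$ such that:*

*(i) $\|\mu^{1/p}\star\nu^{1/p}\|_1\le K|A|^{-\eta}$;*

*(ii) $\|\mu\|_\infty,\|\nu\|_\infty\le K^{2/\eta}/|A|$;*

*(iii) $\mathbf H\big((\mu*\nu)^{*2^m}\big)\le\log|A|+2\eta^{-1}(1+2\eta)^m\log K$ for every integer $m\ge0$.*

*Proof.* Let $c$ be the minimum of $\|f\star g\|_1$ over nonnegative $f,g$ supported on $A$ with $\|f\|_p=\|g\|_p=1$. By compactness the minimum is attained, and $c>0$. Fix a minimizing pair, and put $\mu=f^p$ and $\nu=g^p$. Testing constant functions on $A$ gives $c\le|A+A||A|^{-2/p}\le K|A|^{-\eta}$. This is (i).

For (ii), put $a=\log(|A|\|\mu\|_\infty)\ge0$ and $b=\log(|A|\|\nu\|_\infty)\ge0$. By (2),
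$$K|A|^{-\eta}\ge\|f\|_\infty\|g\|_1\ge\|\mu\|_\infty^{1/p}\|\nu\|_\infty^{1/p-1}.$$
Taking logarithms gives $(1+\eta)a-(1-\eta)b\le2\log K$. Adding the symmetric inequality gives $\eta(a+b)\le2\log K$, which proves (ii).

For (iii), put $f_n=(\mu^{*n})^{1/p}$ and $g_n=(\nu^{*n})^{1/p}$. On $G\times G$ consider
$$F(x,x')=f(x)f_n(x'),\qquad F'(y,y')=g(y)g_n(y').$$
These are tensor products, so $\|F\star F'\|_1=c\,\|f_n\star g_n\|_1$.

Let $\pi(x,x')=x+x'$, and parametrize each fibre by its first coordinate. The restriction $F_s$ becomes the function $x\mapsto f(x)f_n(s-x)$. This function is supported on $A$, and its $\ell^p$ norm is $f_{n+1}(s)$. The same applies to $F'_t$. By the definition of $c$,
$$\|F_s\star F'_t\|_1\ge c\,f_{n+1}(s)g_{n+1}(t).$$
Lemma 3 now gives $c\|f_n\star g_n\|_1\ge c\|f_{n+1}\star g_{n+1}\|_1$. Therefore
$$\|f_n\star g_n\|_1\le K|A|^{-\eta}\qquad\text{for all }n\ge1.\tag{5}$$

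Put
$$h_n=\tfrac12\big(\mathbf H(\mu^{*n})+\mathbf H(\nu^{*n})\big),\qquad\kappa_n=\log K+\eta(h_n-\log|A|).$$
Let $X\sim\mu^{*n}$ and $Y\sim\nu^{*n}$ be independent. By Jensen's inequality,
$$\log\|f_n\star g_n\|_1\ge\mathbf H(X+Y)+\mathbb E\log(f_n\star g_n)(X+Y).$$
The expectation is at least $\mathbb E\log\big(f_n(X)g_n(Y)\big)=-(1+\eta)h_n$. With (5), this gives
$$h_n\le\mathbf H(\mu^{*n}*\nu^{*n})\le h_n+\kappa_n.\tag{6}$$
In particular $\kappa_n\ge0$.

Apply (1) to $\mu^{*n}$ and $\nu^{*n}$ in both orders and average. By (6), this gives $h_{2n}\le h_n+2\kappa_n$, so $\kappa_{2n}\le(1+2\eta)\kappa_n$. Since $h_1\le\log|A|$, we have $\kappa_1\le\log K$. Thus $\kappa_{2^m}\le(1+2\eta)^m\log K$. Finally, $h_n+\kappa_n\le\log|A|+2\kappa_n/\eta$, so (iii) follows from (6). ∎

## 4. The extremizers concentrate on a Bohr set

In Sections 4 and 5, fix $\eta,\varepsilon\in(0,1]$ and an integer $m\ge1$. Put
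$$n=2^m,\qquad\sigma=n^{-1/4},\qquad D=\eta^{-1}(1+2\eta)^mL\ge2.$$
We assume that
$$n\ge(D/\varepsilon)^{C_0},\tag{7}$$
where $C_0$ is a sufficiently large absolute constant. In particular $m\ge C_0$. Let $\mu,\nu$ be given by Proposition 5.

For a nonempty set $\Gamma$ of characters of $G$, define
$$\Theta(x)=(\arg\gamma(x))_{\gamma\in\Gamma}\in\ell^\infty(\Gamma),\qquad B(s)=\{x\in G:\|\Theta(x)\|\le s\}.$$
Here arguments lie in $(-\pi,\pi]$ and $\|\cdot\|$ is the supremum norm.

**Proposition 6.** *There are a set $\Gamma$ and subsets $A_1,A_2\subset A$ such that*
$$\mu(A_1),\ \nu(A_2)\ge1-\varepsilon/10,\qquad A_i-A_i\subset B(\sigma)\quad(i=1,2),$$
*and*
$$|B(1)|\le e^{20D}|A_1|\le e^{20D}|B(\sigma)|.$$

*Proof.* **Almost-periods.** For $1\le j\le n$, the measure $(\mu*\nu)^{*j}$ is bounded by $e^{2D}/|A|$ and has entropy at most $\log|A|+2D$. These entropies therefore lie in an interval of length $4D$. By pigeonholing, some $\omega=(\mu*\nu)^{*j}$ with $1\le j<n$ satisfies
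$$\mathbf H(\omega*\mu*\nu)-\mathbf H(\omega)\le8D/n.$$

Write $\tau_x$ for translation by $x$, and put
$$T(r)=\{x:\mathrm{TV}(\tau_x\omega,\omega)\le r\},\qquad\rho=n^{-1/3}.$$
These sets are symmetric, and $T(r)+T(r')\subset T(r+r')$. By Pinsker's inequality,
$$2\sum_x\mu(x)\,\mathrm{TV}(\tau_x\omega,\omega*\mu)^2\le\sum_x\mu(x)\,\mathrm{KL}(\tau_x\omega\,\|\,\omega*\mu)=\mathbf H(\omega*\mu)-\mathbf H(\omega)\le\frac{8D}{n}.$$

Let $A_1=\{x\in A:\mathrm{TV}(\tau_x\omega,\omega*\mu)\le\rho/2\}$, and define $A_2$ in the same way using $\nu$. Then $A_i-A_i\subset T(\rho)$. By Markov's inequality and (7), both $\mu(A\setminus A_1)$ and $\nu(A\setminus A_2)$ are at most $16Dn^{-1/3}\le\varepsilon/10$. Proposition 5(ii) then gives
$$|A_1|\ge\tfrac12K^{-2/\eta}|A|\ge\tfrac12e^{-2D}|A|.\tag{8}$$

The function $\log\big(e^{2D}/(|A|\omega(x))\big)$ is nonnegative and has $\omega$-mean at most $4D$. So the set $E$ on which it is at most $16D$ satisfies $\omega(E)\ge3/4$ and $|E|\le e^{14D}|A|$. For $x\in T(1/2)$ we have $\omega(E-x)\ge1/4$, while $\sum_x\omega(E-x)=|E|$. Hence
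$$|T(1/2)|\le4e^{14D}|A|\le e^{20D}|A_1|\le e^{20D}|T(\rho)|.\tag{9}$$
It remains to find $\Gamma$ with $T(\rho)\subset B(\sigma)$ and $B(1)\subset T(1/2)$.

**The characters.** Put $q=\lceil20D\rceil$ and $N=\lfloor1/(4q\rho)\rfloor$. By (9), some $r\in\{\rho,2\rho,\dots,N\rho\}$ satisfies
$$|T(r+\rho)|\le(1+\zeta)|T(r)|,\qquad\zeta=e^{20D/N}-1=O(D^2n^{-1/3}).$$
By (7), $2\pi\zeta\le\sigma$. Let $\beta$ be the uniform probability measure on $T(r)$. Its Fourier transform is real. Put
$$\Gamma=\{\gamma:|\widehat\beta(\gamma)|\ge1/2\}.$$

If $x\in T(\rho)$, then $\|\tau_x\beta-\beta\|_1\le2\zeta$. For $\gamma\in\Gamma$ this gives $|1-\gamma(x)|\le4\zeta$, so $|\arg\gamma(x)|\le2\pi\zeta$. Thus $T(\rho)\subset B(\sigma)$.

For the other inclusion, integrate over the dual group with its Haar probability measure. Since $\beta^{*q}$ is supported on $T(1/2)$,
$$I:=\int\widehat\beta^{\,2q}=\|\beta^{*q}\|_2^2\ge\frac1{|T(1/2)|}.$$
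By Parseval and (9), the complement of $\Gamma$ contributes at most $4^{1-q}/|T(r)|\le I/10$ to this integral. If $x\in B(1)$, then $\operatorname{Re}\gamma(x)\ge\cos1>1/2$ for $\gamma\in\Gamma$. Therefore
$$\beta^{*2q}(x)=\int\widehat\beta(\gamma)^{2q}\operatorname{Re}\gamma(x)\,d\gamma\ge\frac{9I}{20}-\frac I{10}>0.$$
It follows that $x\in T(2qr)\subset T(1/2)$. ∎

## 5. A lattice model

Let $H=B(0)$, a finite subgroup of $G$. The nonempty fibres of $\Theta$ are the cosets of $H$. For $s\le1$ put $\Sigma(s)=\Theta(B(s))$, so that $|B(s)|=|H||\Sigma(s)|$. These sets are symmetric, and
$$\Theta(x+y)=\Theta(x)+\Theta(y)\qquad(x,y\in B(1)).\tag{10}$$
In particular, a sum of two elements of $\Sigma(1)$ lies in $\Sigma(1)$ whenever its norm is at most $1$.

Let $V$ be the real span of $\Sigma(\sigma)$. Put $d=\dim V$ and $Q=\{z\in V:\|z\|\le\sigma\}$.

**Lemma 7.** *We have $d\le500D/m$.*

*Proof.* Suppose $\Sigma(\sigma)$ contains $j\le\sigma^{-1/2}$ independent vectors. Their subset sums lie in $\Sigma(\sigma^{1/2})$. By (4) and (10),
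$$|\Sigma(3s)|\ge2^j|\Sigma(s)|\qquad(\sigma^{1/2}\le s\le1/3).$$
We can apply this $\lfloor\log_3\sigma^{-1/2}\rfloor\ge m/16$ times. Proposition 6 then gives $2^{jm/16}\le e^{20D}$, so $j\le500D/m$. Since $\sigma^{-1/2}>500D+1$ by (7), the lemma follows. ∎

By (7), we now have $3d^2\sigma\le1$.

We use the following elementary **path observation**. Suppose $\|z\|,\|z'\|\le R$ and $z'-z=\sum_{i=1}^da_ie_i$, where $a_i\in\mathbb Z$ and $\|e_i\|\le s$. Then there is a path from $z$ to $z'$, with steps $\pm e_i$, whose vertices all have norm at most $R+ds$. To construct it, let $t$ increase from $0$ to $1$, and take a step $\operatorname{sgn}(a_i)e_i$ whenever $ta_i$ reaches a new integer. Every vertex is within $ds$ of the segment $[z,z']$.

**Lemma 8.** *There is a full-rank lattice $\Lambda\subset V$ with $\Lambda\cap Q=\Sigma(\sigma)$ and $\Lambda\cap2dQ\subset\Sigma(1)$.*

*Proof.* The case $d=0$ is trivial. Otherwise, let $\Lambda_0$ be the lattice generated by a basis of $V$ chosen from $\Sigma(\sigma)$. The path observation and (10) show that
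$$z\in\Sigma(2d\sigma),\quad z'\in z+\Lambda_0,\quad\|z'\|\le2d\sigma\quad\Longrightarrow\quad z'\in\Sigma(1).\tag{11}$$

Put $\Lambda=\Lambda_0+(\Sigma(d\sigma)\cap V)$. This set is symmetric. A sum of two elements of $\Sigma(d\sigma)\cap V$ lies in $\Sigma(2d\sigma)\cap V$. It is congruent modulo $\Lambda_0$ to a vector of norm at most $d\sigma$, and that vector lies in $\Sigma(d\sigma)$ by (11). So $\Lambda$ is a group. It is a finite union of cosets of $\Lambda_0$, and hence a lattice. Both assertions now follow from (11) and the inclusion $\Sigma(\sigma)\subset\Lambda$. ∎

### Coordinates

Let $\lambda_1\le\dots\le\lambda_d\le1$ be the successive minima of $\Lambda$ with respect to $Q$. Choose independent vectors $v_i\in\Lambda\cap\lambda_iQ$, and put
$$N_i=\lfloor1/\lambda_i\rfloor\ge1,\qquad V_i=\operatorname{span}(v_1,\dots,v_i).$$

Choose a basis $b_1,\dots,b_d$ of $\Lambda$ such that $b_1,\dots,b_i$ span $V_i$ for each $i$. The coefficient of $v_i$ in $b_i$ is the reciprocal of a nonzero integer. By subtracting integer multiples of $v_1,\dots,v_{i-1}$, we may therefore assume $b_i\in dQ$. Use this basis to identify $\Lambda$ with $\mathbb Z^d$ and $V$ with $\mathbb R^d$.

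Put $w_i=\max\{|x_i|:x\in Q\cap V_i\}$. Since $N_iv_i\in Q$, we have $w_i\ge N_i$. Points attaining these maxima, together with their negatives, span a cross-polytope in $Q$ of volume $2^d\prod w_i/d!$. Minkowski's second theorem gives $\operatorname{vol}Q\le2^d\prod(2N_i)$. Hence $\prod_i(w_i/N_i)\le2^dd!$. Every factor is at least $1$, so
$$\prod_{i\in S}w_i\le2^dd!\prod_{i\in S}N_i\qquad\text{for every }S\subset\{1,\dots,d\}.\tag{12}$$

Two points of $Q$ that agree in the coordinates after the $i$th differ by an element of $2Q\cap V_i$. Consequently:

**(∗)** Among the points of $\Lambda\cap Q$ with given $x_{i+1},\dots,x_d$, the coordinate $x_i$ takes at most $2w_i+1\le3w_i$ values.

## 6. Proof of Theorem 1

Choose an integer $m=O(\log(L/\varepsilon))$ with $2^m\ge(8mL/\varepsilon)^{C_0}$, and put $\eta=1/m$. Then $mL\le D\le8mL$, so (7) holds. Lemma 7 gives $d\le4000L$. In particular,
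$$12^dd!/\varepsilon\le e^{O(D)},\qquad e^D\le(L/\varepsilon)^{O(L)}.$$
Put $k=\lfloor\log_2K+\varepsilon\rfloor$.

**Step 1: transfer to the lattice.** Let $f=\mu^{1/p}1_{A_1}$ and $g=\nu^{1/p}1_{A_2}$. Hölder's inequality gives
$$\|f\|_2^2\ge\mu(A_1)^{1+\eta}|A|^{-\eta}\ge(1-\varepsilon/5)|A|^{-\eta},$$
and the same bound holds for $g$. By Proposition 5(i) and (ii),
$$\frac{\|f\star g\|_1}{\|f\|_2\|g\|_2}\le K':=\frac K{1-\varepsilon/5},\qquad\frac{\|f\|_\infty^2}{\|f\|_2^2},\ \frac{\|g\|_\infty^2}{\|g\|_2^2}\le\frac{2e^{4D}}{|A|}.\tag{13}$$

Translate $f$ and $g$ separately so that both are supported in $B(\sigma)$, and normalize them in $\ell^2$. This preserves (13). Let $\varphi(z)$ and $\psi(z)$ be the $\ell^2$ norms of their restrictions to $\Theta^{-1}(z)$. Then $\varphi$ and $\psi$ have $\ell^2$ norm $1$ and are supported on $\Lambda\cap Q$. By (2), (10) and Lemma 3,
$$\|\varphi\star\psi\|_1\le K'.$$
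Moreover, $\varphi^2$ and $\psi^2$ are bounded by $2e^{4D}|H|/|A|$.

**Step 2: select at most $k$ directions.** Lemma 4 gives a probability measure $u\in\{\varphi^2,\psi^2\}$ with $\sum_xu(x)2^{|S(x)|}\le K'$. Since $2^{k+1}>2^\varepsilon K$ and $2^{-\varepsilon}\le1-\varepsilon/2$,
$$u\{x:|S(x)|\ge k+1\}\le\frac{1-\varepsilon/2}{1-\varepsilon/5}\le1-\frac\varepsilon4.$$
Hence some set $S$ with $|S|\le k$ satisfies $u\{x:S(x)=S\}\ge2^{-d}\varepsilon/4$.

We count the points of $\Lambda\cap Q$ with $S(x)=S$ by choosing $x_d,x_{d-1},\dots,x_1$ in turn. If $i\notin S$, then $x_i$ is determined by the coordinates already chosen. If $i\in S$, there are at most $3w_i$ choices, by (∗). By (12), there are at most $6^dd!\prod_{i\in S}N_i$ such points. Therefore
$$\frac{\varepsilon}{4\cdot2^d}\le\frac{2e^{4D}|H|}{|A|}\;6^dd!\prod_{i\in S}N_i,$$
and so
$$|H|\prod_{i\in S}N_i\ge e^{-O(D)}|A|.\tag{14}$$

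**Step 3: cover $A$.** Choose $y_i\in G$ with $\Theta(y_i)=v_i$, and put
$$P=H+\Big\{\sum_{i\in S}a_iy_i:\ 0\le a_i<N_i\Big\}.$$
Since $N_i\|v_i\|\le\sigma$, repeated use of (10) gives $\Theta(h+\sum a_iy_i)=\sum a_iv_i$ for $h\in H$ and these coefficients. Thus $P$ is proper, has rank at most $k$, and lies in $B(d\sigma)$. By (14) and Proposition 6,
$$e^{-O(D)}|A|\le|P|\le e^{20D}|A|.$$

The set $A_1+P$ lies in a translate of $B(1)$, so $|A_1+P|\le e^{20D}|A_1|$. Ruzsa's triangle inequality gives
$$|A-P|\le\frac{|A_1+A|\,|A_1+P|}{|A_1|}\le Ke^{20D}|A|\le e^{O(D)}|P|.$$
By the covering lemma, $A$ is covered by $e^{O(D)}$ translates of $P-P$. In turn, $P-P$ is covered by $2^{|S|}\le2K$ translates of $P$. This proves the assertion for general $G$.

If $G$ is torsion-free, then $H=\{0\}$. While $|P|>|A|$, replace some side length $N_i\ge2$ by $\lceil N_i/2\rceil$. Each replacement divides $|P|$ by at least $3/2$ and at most doubles the number of translates needed. After $O(D)$ replacements, $|P|\le|A|$. ∎

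## 7. Proof of Theorem 2

Take
$$\varepsilon=1,\qquad\eta=\frac{\theta}{9C_0},\qquad m=\lceil2C_0\log_2(L/\eta)\rceil.$$
Then $(1+2\eta)^m\le2^{3\eta m}\le(L/\eta)^\theta$. Hence $D\le(L/\eta)^{1+\theta}$. It follows that (7) holds and that $D=O(L^{1+\theta}/\theta)$.

Since $G$ is torsion-free, $H=\{0\}$ and $\Theta$ is injective. The basis vectors $b_i\in\Lambda\cap dQ$ lie in $\Sigma(1)$ by Lemma 8. Define a homomorphism $\phi:\Lambda\to G$ by $\phi(b_i)=\Theta^{-1}(b_i)$.

By the path observation, each $z\in\Lambda\cap Q$ is joined to $0$ by a path with steps $\pm b_i$ whose vertices have norm at most $\sigma+d^2\sigma\le1$. Applying (10) along this path gives
$$\Theta(\phi(z))=z\qquad(z\in\Lambda\cap Q).\tag{15}$$

Fix $a\in A_1$. By (8) and (10), the set $\Theta(A_1-a)\subset\Lambda\cong\mathbb Z^d$ has doubling at most $2K^{1+2/\eta}=e^{O(L/\theta)}$. Apply the weak polynomial Freiman–Ruzsa theorem stated in Section 1. It gives a set $A'\subset A_1$ with $|A'|\ge e^{-O(L/\theta)}|A|$ such that
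$$W=\operatorname{span}\Theta(A'-A')$$
has dimension $O(L/\theta)$.

The space $W$ is spanned by lattice vectors, so $P=\phi(\Lambda\cap W\cap Q)$ is a convex progression of rank $\dim W$. Its size is at most $|B(\sigma)|\le e^{20D}|A|$. By (15) and the injectivity of $\Theta$, it contains $A'-A'$. By the covering lemma, $A$ is covered by at most
$$\frac{|A+A'|}{|A'|}\le e^{O(L/\theta)}$$
translates of $P$. ∎
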